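# Steady rise of a long bubble in a narrow tube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a semi-infinite gas bubble rising through a viscous liquid in a vertical tube closed at the top. The liquid obeys the Navier–Stokes equations, and the interface is a free boundary with surface tension. In 1961 Bretherton predicted that the speed vanishes like $(B-B_c)^{9/2}$ at a critical Bond number $B_c\approx0.842$, and that there is no steady rise below $B_c$. We prove that a steadily rising bubble exists for every $B$ slightly larger than $B_c$, and that its speed obeys Bretherton's two-term law. We also prove that steadily rising bubbles, with non-convex noses, exist at arbitrarily small Bond numbers.

*Key words:* Taylor bubble, free boundary, lubrication, pendent drop, critical Bond number.

*A.M.S. subject classification:* 35R35, 76D05, 76D08, 76D45.

## 1. Introduction

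Long bubbles appear in pipelines, medical tubing and porous rocks. In a wide vertical tube they rise under gravity, while the liquid falls past them in a film along the wall. In a narrow tube they seem to be stuck.

Let $R_0$ be the radius of the tube and $U_0$ the speed of the bubble. Let $\varrho,\mu_0,\gamma$ be the density, viscosity and surface tension of the liquid, and $g_0$ the gravity. The Bond, capillary and Laplace numbers are
$$B=\varrho g_0R_0^2/\gamma,\qquad U=\mu_0U_0/\gamma,\qquad L=\varrho\gamma R_0/\mu_0^2 .$$
Throughout, $L\ge0$ is any given continuous function of $B$. This includes Stokes flow ($L=0$) and a fixed liquid in tubes of varying radius ($L=\mathrm{const}\cdot\sqrt B$).

We use cylindrical coordinates $(x,r)$ attached to the bubble, with $x$ pointing downwards and the wall at $r=1$. The gas occupies $\{x>x_a,\ r<1-h(x)\}$, where $h(x_a)=1$ and $0<h<1$ for $x>x_a$. The liquid fills the rest $\Omega$ of the tube. The interface $\Gamma$ has unit normal $n$ pointing into the liquid, and $\kappa$ is the sum of its principal curvatures, positive for a spherical bubble.

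The velocity $u$ and the pressure $P+Bx$ satisfy
$$L(u\cdot\nabla)u-\Delta u+\nabla P=0,\qquad \operatorname{div}u=0\quad\text{in }\Omega, \tag{1.1}$$
$$u=Ue_x\ \text{ on } r=1,\qquad u\cdot n=0,\quad 2D(u)n-(P+Bx)n=\kappa n\ \text{ on }\Gamma, \tag{1.2}$$
$$u\to Ue_x\ \text{ as }x\to-\infty,\qquad h\to\delta,\quad u-w(r)e_x\to0\ \text{ as }x\to+\infty . \tag{1.3}$$
Here $D(u)$ is the symmetric gradient, and
$$w(r)=U+\tfrac B4(1-r^2)+\tfrac B2(1-\delta)^2\log r$$
is the falling film of thickness $\delta$. Conservation of mass reads $\int_{1-\delta}^1wr\,dr=U/2$. It determines $U$ from $B$ and $\delta$, and gives
$$U=\tfrac23B\delta^3(1+O(\delta)). \tag{1.4}$$
A *rising bubble* is an axisymmetric solution of (1.1)–(1.3) with $U>0$, $\Gamma\in C^4$ and $u\in C^3(\overline\Omega)$.

Using matched expansions, Bretherton [4] obtained the law
$$B-0.842\approx1.25\,U^{2/9}+2.24\,U^{1/3}, \tag{1.5}$$
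and concluded that there is no steady rise for $B<0.842$. Our purpose is to derive (1.5) from (1.1)–(1.3), and to show that the second conclusion fails unless the shape of the bubble is restricted.

The mechanism is as follows. Liquid forced through a gap of width $h$ needs a pressure gradient close to $B\delta^3/h^3$. This singular force keeps the interface off the wall and dictates the slope at which the almost static nose must approach it. We justify this expression by comparing the flow with a stream function rescaled to the local width of the gap. The relative error is small uniformly from $h\sim\delta$ outwards, and this allows a fixed point argument. The noses for small $B$ come from a monotonicity formula and a winding argument for the pendent drop equation.

Earlier work on this problem is asymptotic, numerical or experimental. Davies and Taylor [6] treated wide tubes, and Reinelt [13] computed the speed in Stokes flow. For $B<0.842$, Lamstaes and Eggers [12] described the unsteady arrest of the bubble, and Dhaouadi and Kolinski [7] measured its film. Static pendent drops, including those with many bulges, were analysed by Concus and Finn [5] and Wente [14].

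Rigorous results are available for nearly spherical drops [3] and for the lubrication approximation in uniformly thin layers [2, 8]. Here the film is attached to a meniscus of unit size, and its thickness is unknown. We know of no previous existence theorem for (1.1)–(1.3).

Section 2 states the results. Section 3 studies the nose, the transition layer and the flow separately. Section 4 joins them and proves the theorems.

## 2. Main results

The meridian of a static nose, parametrized by arc length $s$, solves
$$r'=\cos\psi,\qquad x'=\sin\psi,\qquad \psi'=k:=\kappa-\frac{\sin\psi}r,\qquad \kappa'=-B\sin\psi . \tag{2.1}$$
For $a>0$, the *profile* $(a,B)$ is the solution with $r(0)=\psi(0)=0$ and $\kappa(0)=a\sqrt B$. It is the profile $(a,1)$ dilated by $B^{-1/2}$.

We call the profile $(a_*,B_*)$ *critical* if there is $s_*>0$ such that
$$r=1,\quad\psi=\pi/2,\quad k=0\ \text{ at }s_*,\qquad 0<r<1,\quad0<\psi<\pi\ \text{ on }(0,s_*).$$
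We call it *convex* if moreover $k>0$ on $[0,s_*)$.

For a critical profile $k'(s_*)=-B_*\ne0$. So for $a$ near $a_*$ the profile $(a,1)$ has a unique inflection point near the critical one. We denote its radius by $R(a)$ and its angle by $\psi=\pi/2-\theta(a)$. The functions $R$ and $\theta$ are smooth, $R(a_*)^2=B_*$ and $\theta(a_*)=0$.

By Lemma 3.2 there is exactly one convex critical profile $(a_c,B_c)$, and
$$\beta:=(R^2)'(a_c)/\theta'(a_c)>0 .$$
By Lemma 3.4 there is exactly one function $H>1$ on $\mathbb R$ such that, for some constants $b$ and $c$,
$$H'''=H^{-3}-1,\qquad (H,H',H'')(+\infty)=(1,0,0),\qquad H=-\tfrac16\xi^3-b\xi+c+o(1)\ \text{ as }\xi\to-\infty. \tag{2.2}$$
The same lemma gives $b>0$.

**Theorem 2.1.** *There is $\eta>0$ such that for every $B\in(B_c,B_c+\eta)$ there exists a rising bubble. As $B\downarrow B_c$, its nose tends to the convex critical profile, its speed tends to zero, and*
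$$B-B_c=k_1U^{2/9}+k_2U^{1/3}+O(U^{4/9}),$$
*where*
$$k_1=(3/2)^{2/9}\,b\,\beta\,B_c^{1/9}>0,\qquad k_2=2(3/2)^{1/3}\,c\,B_c^{2/3}.$$

**Remark 2.1.** The constants $B_c,k_1,k_2$ are those which Bretherton evaluated numerically in (1.5). Their decimal values are not used below. They do not depend on $L$.

The next result concerns tubes below the threshold.

**Theorem 2.2.** *For every $B_0>0$ there are a critical profile $(a_*,B_*)$ with $0<B_*<B_0$ and a sequence of rising bubbles with $B_n\to B_*$ and $0<U_n\to0$, whose noses tend to this profile. In particular, rising bubbles exist at arbitrarily small Bond numbers.*

**Remark 2.2.** When $B_*<B_c$, the limiting nose is not convex, by Lemma 3.2. We expect these bubbles to be unstable, which would reconcile them with experiment. We do not prove uniqueness, stability or instability, or the absence of convex rising bubbles for $B\le B_c$.

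## 3. Some preliminary results on the nose, the film and the flow

We write $t_\pm=\max(\pm t,0)$, and $f\asymp g$ when $f/g$ lies between positive constants.

### 3.1. Static profiles

Following Kenmotsu [10], put $Z=re^{i\psi}$. The equations for $r$ and $\psi$ in (2.1) are equivalent to
$$Z'=1+i\kappa Z. \tag{3.1}$$

**Lemma 3.1.** *Let $f\in C^{1,1/2}$ be odd, and replace the last equation of (2.1) by $\kappa'=-B\sin\psi+f(s)$. The profile exists and is unique until it returns to the axis, and it depends smoothly on $(a,B,f)$. The function $r$ is odd, $x$ is even, and both belong to $C^{4,1/2}$, with locally uniform bounds.*

*Proof.* Only $s=0$ needs attention. By (3.1),
$$\frac{Z(s)}s=\int_0^1\exp\Big(i\int_{ts}^s\kappa\Big)dt,\qquad \psi=\arg\frac{Z(s)}s .$$
For small $|s|$ this makes $\psi$ a smooth functional of $\kappa$, with one more derivative than $\kappa$. Hence
$$\kappa=a\sqrt B+\int_0^s(f-B\sin\psi)$$
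is solved by contraction on a short interval, one-sided or symmetric. Regularity follows by iteration, and parity by uniqueness. ∎

The convex profile with a vertical inflection is classical [4, 5, 14]. We include a proof because we need two strict inequalities.

**Lemma 3.2.** *There is exactly one convex critical profile $(a_c,B_c)$. It satisfies $R'(a_c)<0$ and $\theta'(a_c)<0$.*

*Proof.* Follow the profile $(a,1)$, which has $k(0)=a/2$, up to the first point where $k=0$ or $\psi=\pi/2$. This point exists, since otherwise $\kappa\to-\infty$ although $\kappa=k+r^{-1}\sin\psi>0$. On this arc $\sigma=\sin\psi$ is a function of $r$, with $\sigma_r=k$ and
$$\sigma_{rr}+\frac{\sigma_r}r-\frac\sigma{r^2}+\frac\sigma{\sqrt{1-\sigma^2}}=0,\qquad \sigma\sim\frac{ar}2\ \text{ as }r\to0. \tag{3.2}$$

*Existence.* Let $A_1$ be the set of $a$ for which the arc ends with $\psi<\pi/2$, and $A_2$ the set for which it ends with $k>0$. These sets are disjoint, and $A_2$ is open.

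For $a\in A_1$ the final zero of $\sigma_r$ is simple. Indeed, $\sigma_r=\sigma_{rr}=0$ would give $\sigma_{rrr}=-2\sigma/r^3<0$, so that $\sigma_r<0$ just before. Hence $A_1$ is open.

As $a\to0$, $\sigma/a$ tends to the Bessel function of order one, so small $a$ belong to $A_1$. On the arc we have $\sigma/r=r^{-2}\int_0^r\kappa r\,dr\le a/2$, and thus $k\ge a/2-s$. So large $a$ belong to $A_2$.

By connectedness, some $a_c$ belongs to neither set. Its arc ends at a point $s_c$ with $k=0$ and $\psi=\pi/2$. With $R=r(s_c)$ and $B_c=R^2$, the profile $(a_c,B_c)$ is convex and critical.

*Strict inequalities.* Fix any such $a_c$. Put $v=\partial_a\sigma$ and $v_0=r\sigma_r$, so that $v_0>0$ on $(0,R)$. The linearization $\mathcal L$ of (3.2) satisfies $\mathcal Lv=0$ and, by scaling, $\mathcal Lv_0=-2\tan\psi$. Therefore
$$\mathcal W:=rv_0^2\,(v/v_0)_r=2\int_0^rrv\tan\psi\,dr .$$
Since $v/v_0\to1/a_c$ at $r=0$, a continuity argument shows that $v/v_0\ge1/a_c$ and that $\mathcal W$ is positive and increasing on $(0,R)$.

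Denote by a dot the derivative in $a$ at fixed $s$. Then $v=\dot\psi\cos\psi-k\dot r$, so
$$\frac v{v_0}=\frac1r\Big(\dot\psi\,\frac{\cos\psi}k-\dot r\Big).$$
With $t=s-s_c$ we have $k=-t+O(t^2)$, $\cos\psi=t^2/2+O(t^3)$ and $\dot r'=-\dot\psi\sin\psi$. Letting $t\uparrow0$ gives
$$\frac v{v_0}\to-\frac{\dot r(s_c)}R,\qquad \mathcal W=\frac{r^3k^2}{\cos\psi}\,\frac d{ds}\frac v{v_0}\to R^2\dot\psi(s_c).$$
Thus $R'(a_c)=\dot r(s_c)<0$ and $\theta'(a_c)=-\dot\psi(s_c)<0$.

*Uniqueness.* By the last inequality, every point outside $A_1\cup A_2$ has $A_1$ immediately to its left and $A_2$ immediately to its right. If there were two consecutive such points, the interval between them would be disconnected by $A_1$ and $A_2$. ∎

**Lemma 3.3.** *For every $B_2\in(0,1/50]$ there are a critical profile $(a_*,B_*)$ with $B_*\le B_2$ and a sequence $a_n\to a_*$ with $\theta(a_n)>0$.*

*Proof.* **Step 1: identities.** For a solution of (2.1) with $\kappa>0$, put
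$$J=r\sin\psi-\frac{\kappa r^2}2,\qquad Y=\kappa Z-i,\qquad X=Y-\frac{Br}\kappa,\qquad G=|X|^2-\Big(\frac{Br}\kappa\Big)^2 .$$
Then
$$|Y|^2=1-2\kappa J=(\kappa r-\sin\psi)^2+\cos^2\psi,\qquad G=|Y|^2-2Br^2\cos\psi .$$
Differentiating with (2.1) and (3.1), we find
$$J'=\tfrac B2r^2\sin\psi,\qquad G'=-4Br\cos^2\psi, \tag{3.3}$$
$$X'=i\kappa X+\frac B\kappa\Big[(iY-2)\cos\psi-\frac{Br}\kappa\sin\psi\Big]. \tag{3.4}$$

**Step 2: shooting from the wall.** Let $B\in[B_1,B_2]$, where $B_1>0$ is chosen below, and let $\theta\ge0$ be small in terms of $B_1$ and $B_2$. We solve (2.1) backwards from the inflection point
$$r=1,\qquad\psi=\pi/2-\theta,\qquad\kappa=\cos\theta .$$
We use the variable $\tau=-s$ and continue as long as $J>0$. In this range $r>0$, $0<\psi<\pi$, $\kappa^2\ge1/2$, $|Y|<1$ and $\kappa r\le2$. In particular $G\le2$.

For $\theta=0$ we have $X(0)=-B$ and $G(0)=0$, and by (3.3) $G$ becomes positive at once. By continuity and the monotonicity of $G$, there are $\tau_0,G_0>0$ such that for all small $\theta$
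$$|X(0)+B|\le B/2,\qquad |X|\ge\frac{Br}{2\kappa}\ \text{ for }\tau\ge0,\qquad G\ge G_0\ \text{ for }\tau\ge\tau_0 .$$
Then $|\cos\psi|\le|Y|\le3|X|$, and (3.4) gives
$$|X'/X-i\kappa|\le11B/\kappa\le22B\kappa\le\kappa/2. \tag{3.5}$$
So the angle $A(\tau)=\arg X(0)-\arg X(\tau)$ satisfies $\kappa/2\le dA/d\tau\le3\kappa/2$.

**Step 3: the total angle is finite.** Since $d\kappa/d\tau\le B$, we have $\kappa^2\le1+4BA$. Also $\kappa r\cos\psi=\operatorname{Re}Y\ge\operatorname{Re}X$. Hence, for $\tau\ge\tau_0$,
$$\frac{dG}{dA}\ge\frac{B(\operatorname{Re}Y)^2}{\kappa^2}\ge\frac{BG_0\,\big(\cos(\arg X(0)-A)\big)_+^2}{1+4BA}.$$
The right-hand side has a divergent integral in $A$, while $G\le2$. Therefore $J$ reaches zero at a finite $\tau_e$. Both $\tau_e$ and $A_e(B)=A(\tau_e)$ are bounded uniformly in $\theta$ and $B\in[B_1,B_2]$. The same argument for $B=B_2$ alone gives $A_e(B_2)\le\bar A$, with $\bar A$ depending only on $B_2$.

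At $\tau_e$ we have $|Y|=1$, so $|X|\ge1/2$. By (3.5), $|d\log|X|/dA|\le44B$. Since $|X(0)|\le2B$,
$$A_e(B)\ge\frac1{44B}\log\frac1{4B}.$$
We fix $B_1$ so small that this bound at $B=B_1$ exceeds $\bar A+3\pi$.

**Step 4: some solution reaches the axis.** Suppose $r(\tau_e)>0$ for all $B\in[B_1,B_2]$. Then $\sin\psi=\kappa r/2>0$ at $\tau_e$, so the zero of $J$ is simple and $A_e$ is continuous in $B$. At $\tau_e$,
$$\operatorname{Re}X=r(\kappa\cos\psi-B/\kappa),\qquad\operatorname{Im}X=1-2\cos^2\psi .$$
If $\operatorname{Re}X=0$, then $0<\cos\psi\le2B$ and so $\operatorname{Im}X>0$. Thus the continuous function $\arg X(0)-A_e(B)$ avoids $-\pi/2+2\pi\mathbb Z$. This forces $|A_e(B_1)-A_e(B_2)|<3\pi$, contrary to the choice of $B_1$.

So for each small $\theta$ there is $B\in[B_1,B_2]$ with $Z(\tau_e)=0$. By the uniqueness argument of Lemma 3.1, this solution is a profile.

**Step 5: the limit.** Take $\theta_n\downarrow0$. The resulting profiles $(a_n,B_n)$ have lengths $s_n\ge1$, and $a_n,B_n,s_n$ stay in compact subsets of $(0,\infty)$. Pass to limits $a_*,B_*,s_*$ along a subsequence.

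Away from the apex, $r\sin\psi\ge J$ is bounded below uniformly, because $J$ increases with $s$. So the limit profile has $r>0$ and $0<\psi<\pi$ on $(0,s_*]$. At $s_*$ it has $r=\kappa=1$ and $\psi=\pi/2$.

Since $k'(s_*)<0$, we have $r<1$ just before $s_*$. If $s<s_*$ were the last earlier point with $r=1$, then (3.3) would give
$$\sin\psi(s)=J(s)+\frac{\kappa(s)}2=1+\frac{B_*}2\int_s^{s_*}(1-r^2)\sin\psi>1 .$$
Hence the profile is critical. Finally, $\theta(a_n)=\theta_n>0$ for large $n$. ∎

### 3.2. The transition layer

Equation (2.2) is Bretherton's equation for the region between the nose and the film.

**Lemma 3.4.** *Problem (2.2) has a unique solution $H>1$, and $b>0$. With $\Pi(\xi)=-\xi^3/6-b\xi+c$,*
$$H(\xi)=\Pi(\xi)+\frac12\int_{-\infty}^\xi(\xi-t)^2H(t)^{-3}dt. \tag{3.6}$$
*Moreover $H'<0$, and $H-1,H',H''$ are $O(e^{-3^{1/3}\xi})$ at $+\infty$.*

*Proof.* The characteristic roots at $H=1$ are $-3^{1/3}$ and $3^{1/3}e^{\pm i\pi/3}$. So the stable manifold is a curve. On its branch $H>1$ we have $H'<0<H''$ near $+\infty$.

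These signs persist as $\xi$ decreases, because $-1<H'''<0$. Hence $H$ is global, and $H\to\infty$, $H'''\to-1$ at $-\infty$. Thus $H\sim|\xi|^3/6$, and (3.6) holds with a cubic $\Pi$. Exactly one translation removes its quadratic term.

Integrating $(\frac12H''^2+H')'=H''H^{-3}$ over $\mathbb R$ gives $b=\int H''H^{-3}>0$. ∎

For $\nu\in[3/4,5/4]$ and $M\ge0$, set
$$p_j(\xi)=(1+\xi_-)^{3-j}e^{-\nu\xi_+},\qquad [V]_M=\max_{0\le j\le2}\ \sup_{\xi\ge-M}|V^{(j)}|/p_j .$$

**Lemma 3.5.** *Let $q$ be continuous with $|q|\le p_3$ on $[-M,\infty)$. The problem*
$$V'''+3H^{-4}V=q,\qquad V(0)=0$$
*has a unique solution with $[V]_M<\infty$. It satisfies $[V]_M\le C$, with $C$ independent of $M$ and $\nu$.*

*Proof.* The number $-\nu$ lies strictly between $-3^{1/3}$ and the real parts of the other two roots. Since $H\to1$ exponentially, variation of constants and a Neumann series near $+\infty$ give a particular solution with $[V]_0\le C$. The decaying homogeneous solutions are the multiples of $H'$. As $H'(0)\neq0$, exactly one of them restores $V(0)=0$.

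For $\xi\le0$ let $m(\xi)=1+\sup_{[\xi,0]}|V''|/p_2$. Then $|V|\le Cmp_0$ and $|V'|\le Cmp_1$. The equation gives
$$m(\xi)\le C+C\int_\xi^0(1+|t|)^{-9}m(t)\,dt,$$
and Gronwall's lemma concludes the proof. ∎

### 3.3. The flow around a given surface

Fix a critical profile, and place its endpoint at $x=0$. Let $x_0<0$ be small; it is chosen in Proposition 4.1. For small $\varepsilon>0$, define
$$\lambda(x)=\frac{\varepsilon+x_-}{1+x_-},\qquad d=\lambda^3,\qquad\omega=\frac{\lambda^2e^{-x_+/\varepsilon}}{(1+x_-)^2}\le1 .$$
In the film, $d$ measures the width of the gap and $\omega$ bounds its slope.

The *cell* at $x$ is the set of points whose abscissa is within $d(x)/10$ of $x$. Taking norms over the part of this cell where a function $v$ is defined, we put
$$|v|_{m;x}=\sum_{j\le m}d(x)^j\sup|\nabla^jv|+d(x)^{m+1/2}[\nabla^mv]_{C^{1/2}},\qquad\|v\|_m=\sup_x\frac{|v|_{m;x}}{\omega(x)} .$$

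The weights vary slowly in the variable $t(x)=\int_0^xdx/d$. Precisely, for every $\mu>0$ and all small $\varepsilon$,
$$\frac{d(x)}{d(x')}+\frac{\omega(x)}{\omega(x')}\le C_\mu e^{\mu|t(x)-t(x')|}. \tag{3.7}$$
Indeed, their logarithmic derivatives in $t$ are $O(\lambda^2/(1+x_-))$. This is less than $\mu$ outside a fixed compact subinterval of $(-\infty,0)$, and on that subinterval $d\asymp\omega\asymp1$.

We call a bubble surface $\Gamma$ *admissible*, with constant $K_0$, if the following two conditions hold.

- **(A1)** Its part $x\le x_0$ lies in a fixed small $C^1$ neighbourhood of the critical surface, and is bounded by $K_0$ in $C^{4,1/2}$.
- **(A2)** For $x\ge2x_0$ we have $d/K_0\le h\le\min(K_0d,1/2)$, $|h-\delta|\le K_0\omega$ and $\|h'\|_3\le K_0$.

In this subsection $\Gamma$ is admissible, $B\in[B_*/2,2B_*]$, and $U$ is determined by $B$ and $\delta$ as in (1.4). Thus $U\asymp\varepsilon^9$. Constants may depend on $x_0$ and $K_0$, but not on $\varepsilon$ or $\Gamma$.

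We use the stream function $r^2\varphi$. In components $(x,r)$, the velocity is
$$u_\varphi=(2\varphi+r\varphi_r,\,-r\varphi_x).$$
Let $\Delta_5=\partial_x^2+\partial_r^2+3r^{-1}\partial_r$. We regard $\varphi$ as an axisymmetric function on a domain of $\mathbb R\times\mathbb R^4$, so that $\Delta_5$ is the Laplacian and the axis is not singular.

The vorticity of $u_\varphi$ is $-r\Delta_5\varphi$, and $\Delta u_\varphi=u_{\Delta_5\varphi}$. Equations (1.1)–(1.2), without the normal stress condition, become
$$\begin{gathered}\Delta_5^2\varphi=L\,u_\varphi\cdot\nabla\Delta_5\varphi\ \text{ in }\Omega,\\ \varphi=U/2,\quad\varphi_r=0\ \text{ on }r=1,\qquad\varphi=0,\quad\Delta_5\varphi-2k\partial_n\varphi=0\ \text{ on }\Gamma,\end{gathered} \tag{3.8}$$
where $k$ is the curvature of the meridian. The last condition expresses that the shear stress vanishes. The pressure is recovered up to a constant, since the meridian domain is simply connected. The remaining condition is
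$$\kappa+Bx=N,\qquad N:=-P+2n\cdot D(u)n. \tag{3.9}$$

The next lemma is a weighted estimate of Saint-Venant type, in the spirit of [11].

**Lemma 3.6.** *Suppose $\mathcal M=\|d^4F_1\|_0+\|d^2F_2\|_2$ is finite. The problem*
$$\Delta_5^2\chi=F_1,\qquad\chi=\chi_r=0\ \text{ on }r=1,\qquad\chi=0,\quad\Delta_5\chi-2k\partial_n\chi=F_2\ \text{ on }\Gamma$$
*has a unique axisymmetric solution with $\|\chi\|_4<\infty$, and $\|\chi\|_4\le C\mathcal M$.*

*Proof.* Let $\mathcal V$ be the space of axisymmetric functions which satisfy the three homogeneous boundary conditions and have finite norm
$$\|\chi\|_{\mathcal V}^2=\int\big(|\nabla^2\chi|^2+d^{-2}|\nabla\chi|^2+d^{-4}\chi^2\big)r^3\,dr\,dx .$$
The problem is associated with the bounded form
$$\mathfrak a(\chi,\tilde\chi)=\int\Delta_5\chi\,\Delta_5\tilde\chi\ r^3dr\,dx+2\int_\Gamma k\,\partial_n\chi\,\partial_n\tilde\chi\ r^3ds .$$

*Coercivity.* The field $u=u_\chi$ vanishes on the wall. On $\Gamma$ it is tangent, with $|u|=r|\partial_n\chi|$ and $n\cdot(u\cdot\nabla)u=-k|u|^2$. Integrating the identity $2|D(u)|^2=|\operatorname{curl}u|^2+2\operatorname{div}((u\cdot\nabla)u)$ gives
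$$\mathfrak a(\chi,\chi)=2\int|D(u)|^2r\,dr\,dx .$$

Cut $\Omega$ into unit cylinders ahead of the bubble, one piece around the nose, and meridian pieces of length comparable to $d$ for $x\ge x_0$. Each piece has a side on the wall, where $u=0$. After dilation by $1/d$, the film pieces lie under graphs that are bounded in $C^2$ and bounded away from zero. Korn's constant is stable under $C^1$-small deformations, so it is uniform over all pieces. Hence
$$\int(|\nabla u|^2+d^{-2}|u|^2)\,r\,dr\,dx\le C\mathfrak a(\chi,\chi).$$

On each cross-section,
$$\int|u|^2r\,dr=\int|\nabla\chi|^2r^3dr,\qquad\int\chi^2r^3dr\le Cd^2\int\chi_r^2r^3dr .$$
Moreover $\nabla u$ controls $r\Delta_5\chi$. The local $H^2$ estimate for the Dirichlet Laplacian, applied on the dilated cells, now yields $\|\chi\|_{\mathcal V}^2\le C\mathfrak a(\chi,\chi)$.

*Decay.* Let $m=e^{\mu\tau(x)}$, where $d|\tau'|+d^2|\tau''|\le C$. Leibniz' rule gives
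$$|\mathfrak a(m\chi,m\chi)-\mathfrak a(\chi,m^2\chi)|\le C\mu\|m\chi\|^2_{\mathcal V};$$
the boundary terms cancel because $\chi=0$ on $\Gamma$. So for a fixed small $\mu>0$,
$$\|m\chi\|_{\mathcal V}^2\le C\,\mathfrak a(\chi,m^2\chi). \tag{3.10}$$

Suppose first that the data are supported in the cell at $x'$. They define a functional on $\mathcal V$ of norm at most $C\mathcal M\omega(x')/d(x')$, and the Lax–Milgram theorem gives a solution. Apply (3.10) with $\tau$ a smoothed truncation of $|t(x)-t(x')|$, and then remove the truncation.

Next apply the local Schauder estimates [1] on the dilated cells. Their constants are uniform by (A1) and (A2), and the principal boundary conditions are the clamped and the hinged ones. We obtain
$$|\chi|_{4;x}\le C\mathcal M\,\omega(x')\frac{d(x)}{d(x')}e^{-\mu|t(x)-t(x')|}.$$
For general data we sum over a partition of unity with bounded overlap, evenly spaced in $t$. By (3.7), used with exponent $\mu/4$, the sum is at most $C\mathcal M\omega(x)$.

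Uniqueness follows from (3.10) with $\tau$ a smoothing of $-|t|$. ∎

We can now justify the lubrication formula. Stream functions rescaled across a gap, as in the proof below, were used for rigid bodies in [9].

**Lemma 3.7.** *For small $\varepsilon$, problem (3.8) has a $C^{4,1/2}$ solution whose velocity satisfies (1.3). For $x\ge x_0$,*
$$\frac{dN}{dx}=\frac{B\delta^3}{h^3}(1+\widetilde E),\qquad\|\widetilde E\|_1\le K_1, \tag{3.11}$$
*with $K_1$ independent of $\varepsilon$ and $\Gamma$. For $x\le x_0/8$, $dN/ds$ is an odd function of the arc length from the apex, and is $O(\varepsilon^9)$ in $C^{1,1/2}$.*

*For fixed $\varepsilon$, these derivatives of $N$ depend continuously, in $C^1_{\rm loc}$, on $B$, $\delta$ and $\Gamma\in C^4_{\rm loc}$.*

*Proof.* Write the flat film as
$$r^{-2}\int_{1-\delta}^rwr\,dr=U\,\Phi\Big(\frac{1-r}\delta\Big).$$
Then $\Phi(0)=1/2$ and $\Phi'(0)=\Phi(1)=0$. As $\delta\to0$, $\Phi(\rho)$ converges with all its derivatives on $[0,1]$ to $\frac12-\frac34\rho^2+\frac14\rho^3$.

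For $x\ge3x_0/2$ put $\rho=(1-r)/h(x)$ and $\varphi^0=\Phi(\rho)$. Extend $\varphi^0$ to the rest of $\Omega$, boundedly in $C^{4,1/2}$. We keep $\varphi^0=1/2$, $\varphi^0_r=0$ on the wall and $\varphi^0=0$ on $\Gamma$, and we take $\varphi^0=1/2$ far ahead of the bubble.

Let $I(\varphi)=u_\varphi\cdot\nabla\Delta_5\varphi$. By the chain rule, in the film each of
$$h^4\Delta_5^2\varphi^0,\qquad h^4I(\varphi^0),\qquad h^2(\Delta_5\varphi^0-2k\partial_n\varphi^0)|_\Gamma$$
is a smooth function of $(\rho,h,h',hh'',h^2h''',h^3h'''')$, with derivatives bounded uniformly in $\delta$. Each vanishes at $(\rho,\delta,0,0,0,0)$, because the flat film is an exact parallel flow.

By (A2), these three quantities are bounded in $\|\cdot\|_0$, $\|\cdot\|_0$ and $\|\cdot\|_2$ respectively. The third one involves only two derivatives of $h$. Outside the film the residuals are bounded, and are supported where $d\asymp\omega\asymp1$.

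We seek $\varphi=U(\varphi^0+\chi)$. Then $\chi$ solves the problem of Lemma 3.6 with
$$F_1=-\Delta_5^2\varphi^0+LU\,I(\varphi^0+\chi),\qquad F_2=-\Delta_5\varphi^0+2k\partial_n\varphi^0 .$$
Since $|\varphi^0|_{4;x}\le C$ and $\omega\le1$, the map $\chi\mapsto d^4I(\varphi^0+\chi)$ is Lipschitz on bounded sets, from $\|\cdot\|_4$ to $\|\cdot\|_0$. As $LU=O(\varepsilon^9)$, there is a unique solution in a fixed ball $\|\chi\|_4\le C$. Condition (1.3) holds because $\omega\to0$ at both ends.

We have $\nabla P=u_{\Delta_5\varphi}-L(u\cdot\nabla)u$. Hence $U^{-1}h^3dN/dx$ is a polynomial of degree at most two in the quantities $h^j\nabla^j(\varphi^0+\chi)$, $j\le3$. Its coefficients are smooth in $(h,h',hh'')$, uniformly in $\varepsilon$.

For the flat film this expression equals $B\delta^3/U\asymp1$. In the norm $|\cdot|_{1;x}$ it therefore differs from $B\delta^3/U$ by at most
$$C\big(|h-\delta|_{1;x}+|h'|_{3;x}+|\chi|_{4;x}\big)\le C\omega(x).$$
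This is (3.11). On the nose, the same formula for $\nabla P$ gives the bound $O(U)$, and the parity follows from axial symmetry.

Finally, suppose the data converge. The functions $\chi$ are locally bounded in $C^{4,1/2}$, and each limit point solves the limit problem in the ball of uniqueness. This proves the continuity. ∎

## 4. Proof of the main results

We keep the critical profile and the notation of Section 3.3. We first prescribe the viscous stress and construct the surface which balances it. Lemma 3.7 then returns a new stress.

### 4.1. Construction of the film

Let $\zeta$ be a smooth cutoff, equal to $0$ for $x\le x_0$ and to $1$ for $x\ge x_0/2$. Given functions $E$ and $g$, consider on $[2x_0,\infty)$ the equation
$$\frac{d\kappa}{dx}=-B+g+F,\qquad F=\zeta\,\frac{B\delta^3}{h^3}(1+E).$$
With $W=(1+h'^2)^{1/2}$ we have $\kappa=h''W^{-3}+((1-h)W)^{-1}$. So the equation reads
$$h'''=W^3(F+g-B)+h'Q,\qquad Q=\frac{3h''^2}{W^2}-\frac{W^2}{(1-h)^2}+\frac{h''}{1-h}. \tag{4.1}$$

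**Proposition 4.1.** *There are $x_0<0$ and $K_0$, depending only on the critical profile, with the following property. Let $K\ge1$, and let $\varepsilon$ be small in terms of $K$. Assume that*
$$B\in[B_*/2,2B_*],\qquad|\ell-\varepsilon|\le\varepsilon/4,\qquad\delta=B\ell^3,\qquad\|E\|_1\le K,\qquad\|g\|_{C^{1,1/2}}\le\varepsilon^7,$$
*and that $g=0$ for $x\ge x_0/8$. Then (4.1) has a solution $h_F$ which satisfies (A2) and depends continuously on the data under local convergence.*

*Let $h_S$ be the solution of (4.1) with $F=0$ on $[2x_0,0]$ which equals $h_F$ on $[2x_0,x_0]$. Then, with constants depending on $K$,*
$$h_S(0)=c\delta+O(\varepsilon^5),\qquad h_S'(0)=-bB\ell^2+O(\varepsilon^4),\qquad h_S''(0)=O(\varepsilon^3). \tag{4.2}$$

*Proof.* **Existence.** Put $\xi=x/\ell$, $\nu=\ell/\varepsilon$ and $h=\delta\widetilde H(\xi)$, with $\widetilde H=H+V$ and $V(0)=0$. For $x\ge2x_0$,
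$$\lambda\asymp\ell(1+\xi_-),\qquad d\asymp\ell^3H,\qquad\omega\asymp\ell^2p_1 .$$
Equation (4.1) becomes $V'''+3H^{-4}V=q(V)$, where
$$\begin{aligned}q(V)={}&\big(\widetilde H^{-3}-H^{-3}+3H^{-4}V\big)+(W^3-1)(\widetilde H^{-3}-1)+\ell^2\widetilde H'Q\\&+W^3\big((\zeta E+\zeta-1)\widetilde H^{-3}+g/B\big).\end{aligned}$$

Let $M_0=2|x_0|/\ell$, and suppose $[V]_{M_0}\le\eta_0$ with $\eta_0$ small. Then $\widetilde H\asymp H$, and $h,h',h''$ are $O(|x_0|)$. Let $0\le M\le M_0$. On $[-M,\infty)$ the four terms of $q$ are bounded as follows.

- The first is at most $CH^{-5}V^2\le C[V]_M^2\,p_3$.
- The second and third are at most $C\ell^2p_1\le C\ell^2(1+M)^2p_3$, since $h'=B\ell^2\widetilde H'$.
- The fourth is at most $CK\varepsilon^2p_3$. Indeed $p_1H^{-3}\le Cp_3$, while $(1-\zeta)\widetilde H^{-3}$ and $g$ are $O(\varepsilon^7)$ and vanish for $x\ge0$.

Differentiating these terms with respect to $(V,V',V'')$ gives in the same way
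$$|q(V_1)-q(V_2)|\le C(\eta_0+x_0^2+K\varepsilon^2)\,[V_1-V_2]_{M_0}\,p_3 .$$
Here $C$ does not depend on $x_0$ or $K$, once $\varepsilon$ is small.

Choose $\eta_0$ small, then $x_0$, then $\varepsilon$. By Lemma 3.5 we obtain a contraction of the ball $[V]_{M_0}\le\eta_0$. Its fixed point defines $h_F$. Continuity in the data follows from local compactness and uniqueness in the ball.

Applying Lemma 3.5 on $[-M,\infty)$ and absorbing the quadratic term gives $[V]_M\le CK\ell^2(1+M)^2$. Taking $M=\xi_-$, we get
$$|V^{(j)}|\le CK\lambda^2p_j,\qquad j=0,1,2. \tag{4.3}$$

**Condition (A2).** The bound $[V]_{M_0}\le\eta_0$ gives $h\asymp d$ and $|h-\delta|+|h'|+d|h''|\le C\omega$. Write
$$F-B=B(\widetilde H^{-3}-1)+B(\zeta E+\zeta-1)\widetilde H^{-3}.$$
As above, $|F+g-B|_{1;x}\le C(1+K\varepsilon^2)p_3$. Equation (4.1) then bounds first $|h'''|$, and next $|h'''|_{1;x}$, by $Cp_3$. Since $d^2p_3\le C\omega$, condition (A2) follows. Its constant is independent of $K$ when $K\varepsilon^2\le1$.

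**Proof of (4.2).** Constants may now depend on $K$ and $x_0$. The function $h_S$ exists up to $x=0$ because $x_0$ is small. The difference $v=h_F-h_S$ has zero Cauchy data at $x_0$. On $[x_0,0]$ it satisfies
$$v'''=W^3F+O\big(|v'|+\lambda^2(|v|+|v''|)\big),$$
where $W$ and $F$ are evaluated at $h_F$. By (4.3),
$$W^3F=BH(x/\ell)^{-3}+O(\varepsilon^9\lambda^{-7})=O(\varepsilon^9\lambda^{-9}).$$
Gronwall's lemma gives $|v|+|v'|+|v''|\le C\varepsilon^9\lambda^{-8}$. One integration improves this to $|v'|\le C\varepsilon^9\lambda^{-7}$. Hence
$$v'''=BH(x/\ell)^{-3}+O(\varepsilon^9\lambda^{-7}).$$

Integrate against $(-x)^{2-j}/(2-j)!$ over $[x_0,0]$ and use (3.6). This yields
$$v^{(j)}(0)=B\ell^{3-j}(H-\Pi)^{(j)}(0)+O(\varepsilon^{5-j}),\qquad j=0,1,2 .$$
By (4.3), $h_F^{(j)}(0)=B\ell^{3-j}H^{(j)}(0)+O(\varepsilon^{5-j})$. Subtracting gives (4.2). ∎

### 4.2. Matching the film to the nose

**Proposition 4.2.** *Let $(a_*,B_*)$ be critical. There is $\eta>0$ with the following property. Let $0<\varepsilon<\eta$, and let $a(y)$ be a continuous function on $|y|\le\varepsilon^{5/2}$ such that*
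$$|a(y)-a_*|\le\eta,\qquad\Big|\frac{\tan\theta(a(y))}{bB_*\varepsilon^2}-1\Big|\le\frac14. \tag{4.4}$$
*Then there are such a $y$, a number $\ell\in[3\varepsilon/4,5\varepsilon/4]$ and a rising bubble for which*
$$B=\frac{R(a(y))^2}{(1-y)^2},\qquad\delta=B\ell^3, \tag{4.5}$$
$$y=c\delta+O(\varepsilon^5),\qquad\tan\theta(a(y))=bB\ell^2+O(\varepsilon^4). \tag{4.6}$$
*Its nose tends to the critical profile as $\varepsilon\to0$ and $a(y)\to a_*$.*

*Proof.* Let $s_1$ be the arc length at which the critical profile reaches $x=x_0/4$. Let $\mathcal K$ be the set of $(y,z,\ell,E,f)$ such that
$$|y|,|z|\le\varepsilon^{5/2},\qquad|\ell-\varepsilon|\le\varepsilon/4,\qquad\|E\|_1\le K,\qquad\|f\|_{C^{1,1/2}}\le\varepsilon^8 .$$
Here $E$ is defined on $[x_0,\infty)$, the function $f$ is odd and supported in $[-s_1,s_1]$, and $K$ is fixed in Step 3. The set $\mathcal K$ is convex, and it is compact in $\mathbb R^3\times C^1_{\rm loc}\times C^1$.

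We construct a continuous map of $\mathcal K$ into itself. For a point of $\mathcal K$, put $a=a(y)$ and define $B,\delta$ by (4.5).

**Step 1: the nose.** Place the profile $(a,B)$ so that its inflection point near the wall has abscissa $z$. Written as $r=1-h(x)$ near this point, it satisfies
$$h(z)=y,\qquad h'(z)=-\tan\theta(a),\qquad h''(z)=0 .$$
By (4.1) with $F=g=0$, it has $h'''=-B+O(\varepsilon^2)$ between $z$ and $0$.

Keep the same apex and add the forcing $f$, as in Lemma 3.1. This changes the profile by $O(\varepsilon^8)$. We call the resulting curve the nose. On $[2x_0,0]$ it is a graph $r=1-h_N(x)$, and
$$h_N(0)=y+O(\varepsilon^2|z|+\varepsilon^8),\quad h_N'(0)=-\tan\theta(a)+O(\varepsilon^5),\quad h_N''(0)=Bz+O(\varepsilon^4). \tag{4.7}$$

Define $g(x)=f(s)\,ds/dx$ along the nose. For small $\eta$ it satisfies the assumptions of Proposition 4.1, and $h_N$ solves (4.1) with $F=0$.

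**Step 2: the surface.** Let $h_F,h_S$ be given by Proposition 4.1, and put $m_j=(h_N-h_S)^{(j)}(0)$. By (4.2) and (4.7),
$$\begin{aligned}m_0&=y-c\delta+O(\varepsilon^2|z|+\varepsilon^5),\\ m_1&=bB\ell^2-\tan\theta(a)+O(\varepsilon^4),\\ m_2&=Bz+O(\varepsilon^3).\end{aligned} \tag{4.8}$$
The functions $h_N$ and $h_S$ solve the same regular equation. Hence $h_N-h_F=O(\varepsilon^2)$ in $C^3([2x_0,x_0])$.

Let $\Gamma$ be the nose for $x\le2x_0$. For $x\ge2x_0$, define it by
$$h=(1-\zeta_1)h_N+\zeta_1h_F,$$
where $\zeta_1$ is a fixed smooth cutoff equal to $0$ near $2x_0$ and to $1$ for $x\ge x_0$. For small $\eta$ this surface is admissible, with a constant independent of $K$.

**Step 3: the map.** Apply Lemma 3.7 to $\Gamma$. The constant $K_1$ in (3.11) is independent of $K$. We may therefore fix $K=\max(K_1,1)$, and then decrease $\eta$ if necessary.

Regard $N$ as a function of $x$. With $x(s)$ the abscissa along the nose, set
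$$\tilde f(s)=\big(1-\zeta(x(s))\big)\frac d{ds}N(x(s)).$$
This function is odd, supported in $[-s_1,s_1]$, and $O(\varepsilon^9)$ in $C^{1,1/2}$. Define
$$T(y,z,\ell,E,f)=\Big(y-m_0,\ \ z-\frac{m_2}B,\ \ \Big(\ell^2-\frac{m_1}{bB}\Big)^{1/2},\ \ \widetilde E,\ \ \tilde f\Big).$$

By (4.8), the first two components are $O(\varepsilon^3)$. The square of the third is $\tan\theta(a)/(bB)+O(\varepsilon^4)$. By (4.4) it lies in $[\frac9{16}\varepsilon^2,\frac{25}{16}\varepsilon^2]$, since $B$ is close to $B_*$. Thus $T(\mathcal K)\subset\mathcal K$.

The map $T$ is continuous by Lemma 3.1, Proposition 4.1 and Lemma 3.7. By the Schauder–Tychonoff theorem it has a fixed point.

**Step 4: the fixed point is a solution.** At the fixed point $m_0=m_1=m_2=0$, so $h_N=h_S$. Hence $\Gamma$ coincides with the nose for $x\le x_0$, and there
$$\frac d{ds}(\kappa+Bx)=f=\frac{dN}{ds}.$$
For $x\ge x_0$ we have $h=h_F$. The identities $f=\tilde f$ and $E=\widetilde E$ give
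$$\frac d{dx}(\kappa+Bx)=g+F=(1-\zeta)\frac{dN}{dx}+\zeta\frac{dN}{dx}=\frac{dN}{dx}.$$
So $\kappa+Bx-N$ is constant on $\Gamma$. After adding a constant to $P$, condition (3.9) holds, and we have a rising bubble.

From (4.8) we get first $z=O(\varepsilon^3)$ and then (4.6). The convergence of the nose follows from Lemma 3.1 and from the bound on $h_F-h_S$ in the proof of (4.2). ∎

### 4.3. Proofs of the theorems

*Proof of Theorem 2.1.* We use the convex critical profile. By Lemma 3.2, $R$ is invertible near $a_c$, and
$$R(a)^2=B_c+\beta\tan\theta(a)+O(\theta(a)^2). \tag{4.9}$$
Given $B$ slightly larger than $B_c$, define
$$\varepsilon^2=\frac{B-B_c}{b\beta B_c},\qquad a(y)=R^{-1}\big(\sqrt B\,(1-y)\big).$$
By (4.9), $\tan\theta(a(y))=bB_c\varepsilon^2+O(\varepsilon^{5/2})$, so (4.4) holds. Proposition 4.2 gives a rising bubble, and by (4.5) its Bond number is the prescribed $B$.

From (4.5), (4.6) and (4.9),
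$$B-B_c=b\beta B\ell^2+2cB_c\delta+O(\varepsilon^4).$$
We have $B\ell^2=B^{1/3}\delta^{2/3}$. By (1.4), $\delta=(3U/2B)^{1/3}(1+O(\varepsilon^3))$. Substituting these relations, and using $B=B_c+O(\varepsilon^2)$ and $U\asymp\varepsilon^9$, we obtain the stated expansion. ∎

*Proof of Theorem 2.2.* Apply Lemma 3.3 with $B_2<\min(B_0,1/50)$. For large $n$, use Proposition 4.2 with the constant function $a(y)=a_n$ and with
$$\varepsilon_n^2=\frac{\tan\theta(a_n)}{bB_*}>0 .$$
Then (4.4) holds, and $\varepsilon_n\to0$. The resulting bubbles have $B_n\to R(a_*)^2=B_*$ and $0<U_n\asymp\varepsilon_n^9\to0$. ∎
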